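\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Est}{Est}
\DeclareMathOperator{\Imp}{Imp}

\title{Sampling Correctors from Testers}
\author{Claude}
\date{Autonomous unpublished manuscript}

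\begin{document}
\maketitle

\begin{abstract}
A sampling corrector turns samples from a distribution that nearly has a property into samples from a nearby distribution that has it. Canonne, Gouleakis and Rubinfeld introduced this task and asked when it is cheaper than learning. We answer the question for every property of distributions over $n$ elements, for procedures that restore the property up to a small error while altering nearly as few samples as possible. Up to logarithmic factors, their sample complexity is that of tolerant testing.

We also show that an ordinary tester is enough. Every property testable with $q$ samples can be corrected in this sense, and tolerantly tested, with $O(q^2\log n)$ samples. This is optimal up to a constant for every $q\le n^{1/3}$. It determines the worst-case gap between tolerant and non-tolerant distribution testing, which Chakraborty, Fischer, Ghosh, Mishra and Sen had left open for general properties. More finely, tolerating an amount $\alpha$ of noise never takes more than $\tilde O(q+\alpha q^2)$ samples. For convex properties, we obtain exact correctors that use $O(q^2)$ samples, whatever the size of the domain.
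\end{abstract}

\section{Introduction}

An algorithm that consumes random samples usually relies on some structure in their distribution, and corrupted data may not have that structure. Canonne, Gouleakis and Rubinfeld~\cite{CGR18} proposed to repair the data before the algorithm sees it. Their \emph{sampling correctors} receive samples from a distribution $D$ close to a property $\cP$, and produce samples from a member of $\cP$ close to $D$. Their \emph{sampling improvers} only have to come closer to $\cP$.

One can always correct by learning $D$ and then sampling from the best approximation in $\cP$. The main question of~\cite{CGR18} is when one can do better. That paper does better in several cases, each time with a construction tailored to the property.

In this work we give a general method, which starts from a tester instead of a learner. A tester seems to be of little use for correction. It returns one bit, it does not say which samples are at fault, and it may reject every distribution that is not exactly in $\cP$. We show that its existence nevertheless implies that one can estimate the distance to $\cP$, decide which samples to discard, and generate suitable replacements.

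\subsection{Our model}

Let $\cP$ be any property of distributions over a domain of size $n$, and let $\dist(D)$ be the total variation distance from $D$ to $\cP$. A \emph{filter} looks at one sample at a time, and either lets it through or replaces it by a draw from a fixed distribution. An \emph{$\eps$-faithful improver} draws samples from an arbitrary $D$ and, with high probability, returns a filter that
\begin{enumerate}[(a)]
\item brings $D$ within distance $\eps$ of $\cP$, and
\item replaces a sample with probability at most $\dist(D)+\eps$.
\end{enumerate}
No procedure achieving (a) can alter a sample with probability less than $\dist(D)-\eps$, so (b) is nearly optimal. The filter then yields any number of independent outputs, at the rate of one input per output. Formal definitions are in Section~\ref{sec:model}.

\subsection{Our results}

In this overview, accuracy parameters that are not displayed are constants, and $\tilde O$ hides logarithms of $n$ and $q$.

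\paragraph{Correcting is equivalent to tolerant testing.}
Let $\Imp(\eps)$ be the least number of samples used by an $\eps$-faithful improver for $\cP$. Let $\Est(\eps)\ge1$ be the number needed to estimate $\dist(D)$ within $\eps$, which is the usual quantitative form of tolerant testing~\cite{PRR06}. Proposition~\ref{prop:converse} and Theorem~\ref{thm:equiv} show that for every property,
\[
\Est(2\eps)-O(\eps^{-2})\ \le\ \Imp(\eps)\ \le\ \Est(c\eps)\cdot\mathrm{poly}(\log n,1/\eps),
\]
where $c>0$ is an absolute constant. Thus finding a repair is hardly more expensive than measuring the damage. Up to these factors, faithful correction beats learning exactly when tolerant testing does.

\paragraph{Testable properties are correctable and tolerantly testable.}
Suppose that $\cP$ has a tester with $q$ samples, and assume nothing else. Theorem~\ref{thm:main} gives a faithful improver and a tolerant tester with
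\[
O(q^2\log n)
\]
samples. It also shows that distributions $\alpha$-close to $\cP$ can be told apart from far ones with $\tilde O(q+\alpha q^2)$ samples. Uniformity has $q=\Theta(\sqrt n)$ and requires $\tilde\Omega(\sqrt n+\alpha n)$ samples for this task~\cite{CJKL22}. So the tradeoff known for uniformity is, up to logarithms, the worst that any property can have.

\paragraph{A matching lower bound.}
For every $q\le n^{1/3}$, Theorem~\ref{thm:lower} gives a property that is testable with $O(q)$ samples, but whose tolerant testing takes $\Omega(q^2\log n)$. The same bound holds for producing a single corrected sample, whether or not the improver is faithful. In particular, a property testable with constantly many samples can need $\Omega(\log n)$ to be tested tolerantly, and never needs more than $O(\log n)$.

\paragraph{Exact correction and confidence boosting.}
If $\cP$ is convex, then $O(q^2)$ samples suffice to output a sample from a distribution that is \emph{exactly} in $\cP$, with no failure probability (Theorem~\ref{thm:convex}). For $k$-wise uniformity this is exponentially cheaper than learning. We also show that the confidence of a faithful improver can be boosted in a black-box way (Corollary~\ref{cor:boost}). For faithful improvers, this answers another question of~\cite{CGR18}.

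\subsection{Open problems}

\paragraph{Correctors that rewrite every sample.}
Our upper bounds, and Theorem~\ref{thm:lower}, apply to improvers in the sense of~\cite{CGR18}. The converse direction of our equivalence does need faithfulness: uniformity, for instance, can be corrected by ignoring the data. We do not know how to characterize the cost of correction without this requirement.

\paragraph{Running time.}
Our reductions save samples, but they are not computationally efficient, and in general they cannot be (Remark~\ref{rk:time}). Which natural classes of testers can be converted efficiently?

\subsection{Previous work}

Section~5.3 of~\cite{CGR18} builds a tolerant tester from three ingredients: a tester, a corrector, and an estimator for the distance between two distributions. Our results show that the first ingredient suffices.

Chakraborty, Fischer, Ghosh, Mishra and Sen~\cite{CFGMS22} proved that the gap between tolerant and non-tolerant testing is at most quadratic, up to logarithms, for label-invariant properties and for properties all of whose members are spread out. They left the general case open, and knew of no example with a larger gap. For dense graphs, testability implies distance estimation by a theorem of Fischer and Newman~\cite{FN07}, and Carenini and Seth~\cite{CS26} recently made the loss polynomial. For Boolean functions the implication fails~\cite{FF06}.

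The work closest to ours in technique is that of Blanc and Valiant~\cite{BV25}, which follows~\cite{BLMT22}. They show that a $q$-sample algorithm robust to oblivious corruptions becomes robust to adaptive ones when it is run on a random subsample of $O(q^4\log^2n)$ points. Applying their theorem to a tester gives a tolerant tester with that many samples. We have not seen this consequence stated, but regard it as the best previous general bound. Like them, we use the conditioning (or correlation rounding) method~\cite{Mon08,RT12}. Section~\ref{sec:overview} explains what we add in order to reach the optimal bound and to obtain a filter that can be learned.

Lemma~\ref{lem:smooth} is an application of the moment-matching method from property estimation~\cite{VV11,WY16}. Our lower bound hides a certificate in a small part of the input, an idea used in~\cite{FF06} and, for distribution learning, in~\cite{BBKL23}. Finally, filters for specific families of distributions are a basic tool of algorithmic robust statistics~\cite{DKKLMS16}.

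\section{Preliminaries}

The domain $\Omega$ has size $n\ge2$. A \emph{property} $\cP$ is a nonempty closed set of distributions over $\Omega$, and $\dist(D)=\min_{P\in\cP}\tv(D,P)$. We write $\widehat D_t$ for the empirical distribution of $t$ independent samples from $D$, and $x_+=\max(x,0)$. Entropy $H$, mutual information $I$ and divergence $\KL$ are in nats, while $\log$ is in base $2$.

\paragraph{Testing.}
An \emph{$\eps$-tester} accepts if $D\in\cP$ and rejects if $\dist(D)>\eps$. An \emph{$(\alpha,\alpha')$-tolerant tester} accepts if $\dist(D)\le\alpha$ and rejects if $\dist(D)>\alpha'$. An \emph{$\eps$-estimator} outputs a number within $\eps$ of $\dist(D)$. Each must succeed with probability at least $2/3$.

\paragraph{Tools from probability.}
A function $f$ on a product of $t$ finite sets is \emph{$\lambda$-Lipschitz} if changing one coordinate changes $f$ by at most $\lambda$. We say that $f$ has \emph{spread $\sigma$} if it is $(\sigma/\sqrt t)$-Lipschitz, or if $\sigma=1$ and $f$ takes values in $[0,1]$.

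\begin{fact}\label{fact:transport}
Let $f$ have spread $\sigma$, let $\nu$ be a product distribution, and let $\mu$ be any distribution. Then
\[
|\E_\mu f-\E_\nu f|\le\sigma\sqrt{\KL(\mu\|\nu)/2}
\qquad\text{and}\qquad \Var_\nu f\le\sigma^2/4 .
\]
\end{fact}
\noindent The first bound is Pinsker's inequality for bounded $f$, and Marton's inequality for Lipschitz $f$. The second is immediate for bounded $f$, and follows from the Efron--Stein inequality for Lipschitz $f$. See~\cite{BLM13} for all three. As $\dist(\widehat D_t)$ is a $(1/t)$-Lipschitz function of the sample, we get
\begin{equation}\label{eq:var}
\Var\dist(\widehat D_t)\le\frac1{4t}.
\end{equation}

\section{Our model: definitions}\label{sec:model}

We use the following form of the notions of~\cite{CGR18}.

\begin{definition}[Sampling improver and corrector]
An \emph{$(\eps_0,\eps_1,\eps_2)$-sampling improver} has sample access to a distribution $D$ with $\dist(D)\le\eps_0$. After a preprocessing stage, it answers each request with an independent draw from some distribution $\tilde D$, using more samples from $D$ if it wishes. With probability at least $2/3$ over the preprocessing, $\tv(\tilde D,D)\le\eps_1$ and $\dist(\tilde D)\le\eps_2$. It is a \emph{sampling corrector} if $\eps_2=0$.
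\end{definition}

\begin{definition}[Filter]
A \emph{filter} $F$ consists of a function $w\colon\Omega\to[0,1]$ and a \emph{replacement distribution} over $\Omega$. On input $x$, it outputs a fresh draw from the replacement distribution with probability $w(x)$, and outputs $x$ otherwise. We write $F(D)$ for the law of its output when $x\sim D$, and set $\cost_D(F)=\E_{x\sim D}\,w(x)$.
\end{definition}

Since $\tv(D,F(D))\le\cost_D(F)$, every filter satisfies
\begin{equation}\label{eq:triangle}
\dist(D)\le\cost_D(F)+\dist(F(D)).
\end{equation}
By the data processing inequality, replacing $D$ by $D'$ changes each of the two terms on the right by at most $\tv(D,D')$.

\begin{definition}[Faithful improver]
An \emph{$\eps$-faithful improver} with $m$ samples is an algorithm that, for every $D$, draws $m$ samples from $D$ and with probability at least $9/10$ returns a filter $F$ such that
\[
\cost_D(F)\le\dist(D)+\eps\qquad\text{and}\qquad\dist(F(D))\le\eps .
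\]
\end{definition}

Such an algorithm is an $(\eps_0,\eps_0+\eps,\eps)$-sampling improver for all $\eps_0$ at once. When it succeeds, any $N$ of its outputs are jointly $N\eps$-close to independent samples from a member of $\cP$.

\begin{remark}[On running time]\label{rk:time}
Consider the distributions that put mass $0.99$ on a Boolean formula of a given length and $0.01$ on an assignment satisfying it. This property can be tested in polynomial time. The point mass on a formula is at distance $0.01$ from it if the formula is satisfiable, and at distance $1$ otherwise. So no general reduction from tolerant testing to testing runs in time $\mathrm{poly}(q,\log n)$, unless $\mathsf{NP}\subseteq\mathsf{BPP}$.
\end{remark}

\section{A warmup: exact correcting of convex properties}

We start with a case in which the square of the testing complexity comes simply from the birthday bound.

\begin{theorem}\label{thm:convex}
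Let $\cP$ be convex, with an $\eps$-tester using $q$ samples, and let $\eta\in(0,1)$. There is an algorithm that draws $t=\lceil8q^2+\eta^{-2}\rceil$ samples from any $D$ and outputs one sample, whose law $\tilde D$ satisfies $\tilde D\in\cP$ and $\tv(\tilde D,D)\le\dist(D)+\eps+\eta$.
\end{theorem}

\begin{proof}
The algorithm outputs a sample from a member $\Pi$ of $\cP$ nearest to $\widehat D_t$. Then $\tilde D=\E\,\Pi$ lies in $\cP$ by convexity. Since $D=\E\widehat D_t$, Jensen's inequality gives $\tv(\tilde D,D)\le\E\dist(\widehat D_t)$. Let $P\in\cP$ be nearest to $D$. Coupling the samples of $D$ and $P$ optimally, we get
\[
\E\dist(\widehat D_t)\le\dist(D)+\E\dist(\widehat P_t).
\]
Now run the tester on $\widehat P_t$. Unless it picks one of the $t$ samples twice, which has probability at most $q^2/(2t)\le1/16$, it sees independent samples from $P$. So it accepts with probability at least $0.6$ overall. It accepts with probability at most $1/3$ when $\dist(\widehat P_t)>\eps$, and hence $\Pr[\dist(\widehat P_t)\le\eps]\ge0.4$. By~\eqref{eq:var} and Chebyshev's inequality, $\E\dist(\widehat P_t)\le\eps+1/\sqrt t\le\eps+\eta$.
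\end{proof}

For example, fix $k$ and consider the $k$-wise uniform distributions on $\{0,1\}^d$. They form a convex property that is testable with $d^{O(k)}/\eps^2$ samples~\cite{AAKMRX07}, and so can be corrected exactly with $d^{O(k)}/\eps^4$ samples. Learning them takes $2^{\Omega(d)}$ samples. Indeed, there is a linear code of size $d^{O(k)}$ with dual distance greater than $k$, and every mixture of the uniform distributions on its cosets is $k$-wise uniform.

\section{Learning a filter}\label{sec:filter}

This section proves the proposition behind both of our general upper bounds. Fix $\delta=10^{-5}$.

\begin{definition}[Rejection rule]
A function $\varphi\colon\Omega^t\to[0,1]$ is an \emph{$\eps$-rejection rule} if $\E_{P^{\otimes t}}\varphi\le\delta$ for every $P\in\cP$, and $\E_{Q^{\otimes t}}\varphi\ge1/2$ whenever $\dist(Q)>\eps$.
\end{definition}

\begin{proposition}\label{prop:filter}
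Let $\eta\in(0,1]$, and let $\varphi$ be an $\eps$-rejection rule on $t\ge\eta^{-2}$ samples. Suppose that either
\begin{enumerate}[(A)]
\item $\kappa=t^2$ and $1/t\le\alpha\le1$; or
\item $\kappa=t/\eta^2$, $\alpha=1$, and $\varphi$ is $1/(\eta t)$-Lipschitz.
\end{enumerate}
Then there is an algorithm that draws $O(\alpha\kappa\log(n/\alpha)/\eta^2)$ samples from any $D$ and, with probability at least $9/10$, either correctly declares that $\dist(D)>\alpha$, or returns a filter $F$ with
\[
\cost_D(F)\le\dist(D)+O(\eta)\qquad\text{and}\qquad\dist(F(D))\le\eps+O(\eta).
\]
\end{proposition}

\subsection{Overview and discussion}\label{sec:overview}

The algorithm draws a large sample and looks for the cheapest way to edit it so that $\varphi$ rarely rejects a random subsample. The danger is overfitting: the edits may exploit accidents of the sample, and say nothing about fresh draws from $D$. To rule this out, we condition on the first few edited points. The following ones then become nearly independent, so they look like the output of a filter.

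Three more ideas are needed. First, an edited point carries $\log n$ bits, and conditioning on whole points would pay this factor twice. We describe the edits instead by a one-bit flag per point and a short list of replacements, so that only the list pays for $\log n$. Second, the filter must be computable without knowing $D$. We therefore draw $D$ from a prior and decouple the points and the flags separately, conditioning on $D$ only for the points. The minimax theorem then removes the prior. Third, a Lipschitz rule cannot detect dependence that is small \emph{per sample}. This is why case (B) is linear in $t$, while case (A) is quadratic.

\subsection{Decoupling the flags}

Let $D$ be a random distribution taking finitely many values. Given $D$, let $X_1,\dots,X_m$ be independent samples from it. Let $B_1,\dots,B_m$ be random bits and let $Z$ be a random variable with finite range. These may depend on the whole sample. We only assume that the joint law of $(D,Z,(X_1,B_1),\dots,(X_m,B_m))$ is invariant under permutations of the $m$ pairs. For $0\le k<m$, define
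\[
Z_k=(Z,X_{\le k},B_{\le k}),\qquad
w_k(x)=\Pr[B_{k+1}=1\mid X_{k+1}=x,\,Z_k],\qquad
D_k=\text{law of }X_{k+1}\text{ given }(D,Z_k),
\]
with $w_k(x)=0$ if the condition has probability zero. Note that $w_k$ is determined by $Z_k$ alone.

\begin{lemma}\label{lem:decouple}
Let $J,t\ge1$ be integers with $K=Jt<m$, and set
\[
\beta=H(B_1),\qquad\gamma=\frac{H(Z)+K\beta}{m-K},\qquad\Delta=\frac{t^2(\beta+\gamma)}{K}.
\]
There is $k\le K-t$ with the following properties. Let $T=\{k+1,\dots,k+t\}$. Given $(D,Z_k)$, draw independent pairs $(X'_j,B'_j)_{j\in T}$, where $X'_j\sim D_k$ and $B'_j=1$ with probability $w_k(X'_j)$. Then
\begin{enumerate}[(i)]
\item $\E\,\tv(D_k,D)\le\sqrt{\gamma/2}$;
\item if $f(z,\cdot)$ is a function on $(\Omega\times\{0,1\})^t$ of spread $\sigma$ for every $z$, then
\[
\bigl|\E f(Z_k,X_T,B_T)-\E f(Z_k,X'_T,B'_T)\bigr|\le\sigma\sqrt\Delta .
\]
\end{enumerate}
\end{lemma}

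\begin{proof}
For $0\le k\le K$, let
\[
h_k=H(B_{k+1}\mid X_{k+1},Z_k),\qquad g_k=I(X_{k+1};Z_k\mid D)=\E\KL(D_k\|D).
\]
Clearly $0\le h_k\le\beta$. Given $(D,X_{\le k})$, the remaining $X_j$ are independent with law $D$. By symmetry, and by superadditivity of mutual information for independent variables,
\[
(m-k)g_k=\sum_{j>k}I(X_j;Z,B_{\le k}\mid D,X_{\le k})\le I(X_{>k};Z,B_{\le k}\mid D,X_{\le k})\le H(Z)+k\beta .
\]
So $0\le g_k\le\gamma$, and (i) holds for every $k\le K$ by Pinsker's and Jensen's inequalities. By telescoping, some $k\in\{0,t,\dots,(J-1)t\}$ satisfies
\begin{equation}\label{eq:pigeon}
t(h_k-h_{k+t})+t(g_{k+t}-g_k)\le t(\beta+\gamma)/J=\Delta .
\end{equation}
Fix this $k$.

Let $\Delta_1$ be the expected divergence of the law of $B_T$ given $(X_T,Z_k)$ from the product of Bernoulli laws with means $w_k(X_j)$. By symmetry, $\Delta_1=th_k-H(B_T\mid X_T,Z_k)$. Expand the last entropy by the chain rule. The term of $B_j$ can only decrease if we condition on $Z$, on $X_j$, and on all the other pairs among the first $k+t+1$, and it then equals $h_{k+t}$. Hence $\Delta_1\le t(h_k-h_{k+t})$.

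Let $\Delta_2$ be the expected divergence of the law of $X_T$ given $(D,Z_k)$ from $D_k^{\otimes t}$. In the same way,
\begin{align*}
\Delta_2&=tH(X_{k+1}\mid D,Z_k)-H(X_T\mid D,Z_k)\\
&\le t\bigl(H(X_{k+1}\mid D,Z_k)-H(X_{k+t+1}\mid D,Z_{k+t})\bigr)=t(g_{k+t}-g_k).
\end{align*}
By~\eqref{eq:pigeon}, $\Delta_1+\Delta_2\le\Delta$.

Finally, let $\bar f(Z_k,x)$ be the mean of $f(Z_k,x,b)$ over independent bits $b_j$ with means $w_k(x_j)$. As a function of $x\in\Omega^t$, it also has spread $\sigma$. Apply Fact~\ref{fact:transport} first given $(X_T,Z_k)$, and then given $(D,Z_k)$. With Jensen's inequality, this yields
\[
|\E f(Z_k,X_T,B_T)-\E\bar f(Z_k,X_T)|\le\sigma\sqrt{\Delta_1/2},\qquad
|\E\bar f(Z_k,X_T)-\E\bar f(Z_k,X'_T)|\le\sigma\sqrt{\Delta_2/2}.
\]
The two bounds add up to at most $\sigma\sqrt\Delta$, and $\E\bar f(Z_k,X'_T)=\E f(Z_k,X'_T,B'_T)$. This proves (ii).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:filter}}

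In both cases, $\varphi$ has spread $\sigma=\sqrt\kappa/t$ and is $(\kappa/t^2)$-Lipschitz. Moreover,
\begin{equation}\label{eq:relations}
\alpha\kappa\ge t,\qquad\alpha^2\kappa\ge1,\qquad t\le\eta^2\kappa .
\end{equation}
Set $C=202/\delta^2$, $\ell=\ln(2n/\alpha)$, and
\[
s=\lceil\alpha^2\kappa/\delta\rceil,\qquad K=t\lceil C\ell\alpha\kappa/t\rceil,\qquad m=\lceil2K/\eta^2\rceil .
\]
The algorithm draws $m$ samples $X_1,\dots,X_m$. By~\eqref{eq:relations}, this number is of the required order.

\paragraph{First step: repairing the sample.}
For a list $R\in\Omega^s$ and a block $(x,b)\in(\Omega\times\{0,1\})^t$, let $\varphi_R(x,b)=\E\varphi(y)$. Here $y_j=x_j$ if $b_j=0$, and $y_j$ is an independent, uniformly chosen entry of $R$ if $b_j=1$. The function $\varphi_R$ has spread $\sigma$.

A \emph{repair} of the sample is a pair $(b,R)\in\{0,1\}^m\times\Omega^s$. Its \emph{rate} is the fraction of ones in $b$. Its \emph{score} is the average of $\varphi_R$ over all ordered blocks of $t$ pairs $(X_j,b_j)$ with distinct indices. The repair is \emph{admissible} if its score is at most $200\delta$ and its rate is at most $\min(100\alpha,\alpha+5\eta)$.

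If there is no admissible repair, set $Z=\bot$ and $B=0$, and declare that $\dist(D)>\alpha$. Otherwise, choose $(B,R)$ uniformly among the admissible repairs of least rate. Let $a$ be this rate rounded up to a multiple of $\eta$, and set $Z=(R,a)$. We claim that for every $D$, with probability at least $0.97$,
\begin{equation}\label{eq:cheap}
\text{either}\quad Z=\bot\text{ and }\dist(D)>\alpha,\qquad\text{or}\quad Z\ne\bot\text{ and }a\le\dist(D)+6\eta .
\end{equation}

Write $d=\dist(D)$. If $d>\alpha$, the claim follows from the bound on admissible rates. So let $d\le\alpha$, and let $P\in\cP$ be nearest to $D$. Consider the random repair that flags each $X_j$ independently with probability $(1-P(X_j)/D(X_j))_+$, and draws the entries of its list independently from $(P-D)_+/d$ (arbitrarily if $d=0$). Each point is flagged with probability $d$. Replacing the flagged points by fresh draws from $(P-D)_+/d$ would give independent samples from $P$.

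Using random entries of the list instead makes a difference only at those flagged positions that pick a list index already used in the block. Their expected number is at most $t^2d^2/s$. The expected score is therefore at most $\delta+(\kappa/t^2)\,t^2\alpha^2/s\le2\delta$. By Markov's inequality, applied twice, and Chebyshev's inequality, with probability at least $0.97$ the score is at most $200\delta$ and the rate is at most $\min(100\alpha,d+5\eta)$. This proves~\eqref{eq:cheap}.

\paragraph{Second step: extracting a filter.}
Suppose for now that $D$ is drawn from a known, finitely supported prior. The first step treats the indices symmetrically, so Lemma~\ref{lem:decouple} applies. Let us bound its parameters.

A bit of mean $p$ has entropy at most $p\ln(e/p)$, and $\E B_1\le\min(1,100\alpha)$. Thus $\beta\le\min(1,100\alpha\ell)$. Next, $H(Z)\le s\ln n+\ln(3+1/\eta)\le s\ln n+2/\eta^2$, and $s\ln n\le\alpha K$. Since $m-K\ge K/\eta^2$,
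\[
\gamma\le\eta^2(\alpha+\beta)+2/K .
\]
By~\eqref{eq:relations}, $2/K\le\min(\alpha,\eta^2)$. It follows that $\gamma\le3\eta^2$ and $\beta+\gamma\le202\alpha\ell$, and hence
\begin{equation}\label{eq:Delta}
\Delta\le\delta^2t^2/\kappa .
\end{equation}

Let $k$ be given by the lemma. If $Z\neq\bot$, the algorithm returns the filter $F$ whose function is $w_k$ and whose replacements are uniformly chosen entries of $R$. It can compute $w_k$ from $Z_k$ and the prior.

\paragraph{Third step: analysis of the filter.}
We apply Lemma~\ref{lem:decouple}(ii) to two functions, both defined to be zero when $Z=\bot$.

The first is $\varphi_R(x,b)$. By symmetry, its mean on $(X_T,B_T)$ is the expected score, which is at most $200\delta$. By~\eqref{eq:Delta}, $\sigma\sqrt\Delta\le\delta$. Therefore
\[
\E\bigl[\mathbf 1_{Z\ne\bot}\cdot\E_{F(D_k)^{\otimes t}}\varphi\bigr]\le201\delta .
\]
As $\varphi$ is a rejection rule, the probability that $Z\ne\bot$ and $\dist(F(D_k))>\eps$ is at most $402\delta<0.01$.

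The second is $(\frac1t\sum_jb_j-a)_+$, which has spread $1/\sqrt t$. The average of $t$ of the bits of $B$, chosen without replacement, has mean at most $a$ and variance at most $1/(4t)$. By symmetry, the mean of this function on $(X_T,B_T)$ is thus at most $\eta/2$. By~\eqref{eq:relations} and~\eqref{eq:Delta}, $\sqrt{\Delta/t}\le\delta\eta$. So its mean on $(X'_T,B'_T)$ is at most $\eta$, and Jensen's inequality gives
\[
\E\bigl[\mathbf 1_{Z\ne\bot}\cdot(\cost_{D_k}(F)-a)_+\bigr]\le\eta .
\]

Lemma~\ref{lem:decouple}(i) gives $\E\,\tv(D_k,D)\le2\eta$. By Markov's inequality and a union bound, with probability at least $0.97$ we have either $Z=\bot$, or all of $\dist(F(D_k))\le\eps$, $\cost_{D_k}(F)\le a+100\eta$ and $\tv(D_k,D)\le200\eta$. In the second case,
\begin{equation}\label{eq:good}
\cost_D(F)\le a+300\eta\qquad\text{and}\qquad\dist(F(D))\le\eps+200\eta .
\end{equation}
Together with~\eqref{eq:cheap}, this shows that the algorithm succeeds with probability at least $0.94$ under the prior.

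\paragraph{Fourth step: removing the prior.}
Round $w_k$ down to multiples of $\eta$, which affects~\eqref{eq:good} by at most $\eta$. The possible outputs now lie in a finite set that does not depend on the prior. Let $\mathcal A$ be the finite set of maps from $\Omega^m$ to these outputs, and let $v_D\in[0,1]^{\mathcal A}$ list their success probabilities on $D$. We have shown that every convex combination of the vectors $v_D$ has a coordinate that is at least $0.94$. The same then holds throughout their closed convex hull, which is compact. By the minimax theorem, some distribution over $\mathcal A$ succeeds with probability at least $0.94$ on every $D$. \qed

\section{Connections to testing and tolerant testing}

\subsection{From correcting to tolerant testing}

The frequency with which a good filter intervenes reveals the distance to the property.

\begin{proposition}\label{prop:converse}
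An $\eps$-faithful improver with $m$ samples yields a $2\eps$-estimator with $m+O(\eps^{-2})$ samples.
\end{proposition}

\begin{proof}
If the improver succeeds, then $|\cost_D(F)-\dist(D)|\le\eps$ by~\eqref{eq:triangle}. The cost is the mean of a known function with values in $[0,1]$, so $O(\eps^{-2})$ fresh samples determine it within $\eps$ with probability $9/10$.
\end{proof}

In particular, a faithful improver can check its own output.

\begin{corollary}[Confidence boosting]\label{cor:boost}
Given black-box access to an $\eps$-faithful improver with $m$ samples, and $p\in(0,1/2)$, one can obtain a $5\eps$-faithful improver that fails with probability at most $p$ and uses $O((m+\eps^{-2})\log(1/p))$ samples.
\end{corollary}

\begin{proof}
Generate $O(\log(1/p))$ filters independently, so that with probability $1-p/2$ at least one run succeeds. On a single fresh sample of the stated size, estimate each $\cost_D(F)$ within $\eps$ and each $\dist(F(D))$ within $2\eps$. For the distances, pass the sample through $F$ and take the median of $O(\log(1/p))$ runs of Proposition~\ref{prop:converse}. By a union bound, all estimates are accurate with probability $1-p/2$. Among the filters whose estimated distance is at most $3\eps$, return one of least estimated cost. Its distance is at most $5\eps$ and its cost at most $\dist(D)+3\eps$.
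\end{proof}

\subsection{From testing to correcting and tolerant testing}

\begin{theorem}\label{thm:main}
Let $\cP$ be any property with an $\eps$-tester using $q$ samples. Let $\eta\in(0,1)$ and $t=q+\eta^{-2}$.
\begin{enumerate}[(i)]
\item There is an algorithm that draws $O(t^2\log n/\eta^2)$ samples from any $D$ and, with probability at least $9/10$, returns a filter $F$ with $\cost_D(F)\le\dist(D)+\eta$ and $\dist(F(D))\le\eps+\eta$.
\item For every $\alpha\in[0,1]$, there is an $(\alpha,\alpha+\eps+\eta)$-tolerant tester with sample complexity
\[
O\Bigl(\eta^{-2}\min\bigl\{t^2\log n,\ (t+\alpha t^2)\log(nt)\bigr\}\Bigr).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We prove the statements with $O(\eta)$ in place of $\eta$ in the guarantees; rescaling $\eta$ then changes only constants. Take the majority of constantly many runs of the tester, so that it errs with probability at most $\delta$. Pad it with ignored samples, so that it reads $t'=\Theta(t)$ samples with $t'\ge t$. Its rejection probability is an $\eps$-rejection rule.

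Part (i) is case (A) of Proposition~\ref{prop:filter} with $\alpha=1$, since the declaration $\dist(D)>1$ is never correct.

For (ii), apply case (A) with either $1$ or $\max(\alpha,1/t')$ in the role of $\alpha$, whichever takes fewer samples. Reject if the algorithm declares that $D$ is far. Otherwise, estimate the cost of its filter within $\eta$. If both steps succeed, then by~\eqref{eq:triangle} the estimate lies between $\dist(D)-\eps-O(\eta)$ and $\dist(D)+O(\eta)$. It remains to compare it with a threshold $\alpha+O(\eta)$.
\end{proof}

\begin{remark}[An explicit estimator]
Estimating the distance does not require the minimax step. Take $\alpha=1$ and the prior concentrated on $D$. Then~\eqref{eq:triangle}, \eqref{eq:cheap} and~\eqref{eq:good} show that with probability at least $0.94$, the number $a$ itself lies between $\dist(D)-\eps-O(\eta)$ and $\dist(D)+O(\eta)$. So it suffices to report the least fraction of the sample that must be replaced, from a short list, for the tester to accept most subsamples.
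\end{remark}

\subsection{From tolerant testing to correcting}

Starting from an estimator, we can avoid the quadratic loss.

\begin{theorem}\label{thm:equiv}
Let $\cP$ be any property with an $\eps$-estimator using $\tau\ge1/\eps$ samples, where $\eps\le1/2$. Then $\cP$ has an $O(\eps)$-faithful improver with $O(\tau\log\tau\cdot\log n/\eps^5)$ samples.
\end{theorem}

To use case (B) of Proposition~\ref{prop:filter}, we need a Lipschitz rejection rule, and the estimator need not be Lipschitz. The next lemma lets us use the empirical distance in its place.

\begin{lemma}\label{lem:smooth}
Under the assumptions of Theorem~\ref{thm:equiv}, there is $t=O(\tau\log\tau/\eps)$ with $t\ge1/(\delta\eps^2)$ such that $|\E\dist(\widehat D_t)-\dist(D)|\le204\eps$ for every $D$.
\end{lemma}

\begin{proof}
We perturb $D$ and $\widehat D_t$ slightly, in such a way that the estimator cannot tell the results apart. Set
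\[
\theta=\tau/\delta,\qquad L=\lceil\log(60\theta)\rceil,\qquad U=2L^2/\eps,\qquad t=\lceil22\theta L/\eps\rceil .
\]

\emph{Matching moments.} Let $p$ be a polynomial of degree at most $L$. The Markov brothers' inequality bounds $|p'|$ on $[0,U]$ by $(2L^2/U)\max_{[0,U]}|p|$. Hence $|p(1)-p(0)|\le\eps\max_{[0,U]}|p|$. On this finite-dimensional space, the dual unit ball of the maximum norm is the convex hull of the functionals $p\mapsto\pm p(u)$. So there are finitely supported nonnegative measures $\mu_0,\mu_1$ on $[0,U]$, of combined mass at most $\eps$, such that $p(1)-p(0)=\int p\,d\mu_0-\int p\,d\mu_1$ for all such $p$. For $i\in\{0,1\}$, let $\nu_i$ be $\mu_i$ plus a unit atom at the point $i$. Then $\nu_0$ and $\nu_1$ have the same moments of degrees $0,\dots,L$.

\emph{Two random measures.} To an atom of mass $c$ at $u>0$, associate a random measure on $\Omega$ as follows: draw $\mathrm{Poisson}(ct/u)$ points from $D$, and give each of them weight $u/t$. To an atom of mass $c$ at $0$, associate $cD$. In both cases the expected total weight is $c$. Let $\Lambda_i$ be the sum of independent such measures over the unit atom at $i$ and the atoms of $\mu_i$. Then
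\[
\Lambda_0=D+E_0,\qquad\Lambda_1=(N/t)\,\widehat D_N+E_1,\qquad N\sim\mathrm{Poisson}(t),
\]
where $E_0$ and $E_1$ have expected total weight at most $\eps$. We take $\widehat D_N$ and $\widehat D_t$ from the same infinite sequence of samples.

\emph{They are indistinguishable.} In experiment $i$, we observe a Poisson process on $\Omega$ of intensity $\theta\Lambda_i$. A point of weight $u/t$ is observed $\mathrm{Poisson}(\theta u/t)$ times. The observation is thus a union of clusters, each consisting of $k\ge1$ copies of some $x\in\Omega$. The numbers of clusters of the various types $(x,k)$ are independent Poisson variables, with means
\[
\theta D(x)\int\psi_k(\theta u/t)\,d\nu_i(u),\qquad\text{where }\psi_k(y)=e^{-y}y^{k-1}/k!\,.
\]
This formula also accounts for atoms at $u=0$, which give only single copies.

Expand $\psi_k$ in powers of $y$. The terms of degree at most $L$ contribute equally to both experiments. In degree $r>L$, the absolute values of the coefficients, summed over $k$, are at most $2^{r+1}/(r+1)!\le2^r/r!$. For $0\le y\le\theta U/t\le L/11$, we have $(2y)^r/r!\le(2ey/r)^r\le2^{-r}$. So the two families of means differ by at most $3\theta2^{-L}\le0.05$ in $\ell_1$ norm. This bounds the total variation distance between the two observations.

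\emph{Running the estimator.} Given $\Lambda_i$, the observed points, in random order, are independent samples from the normalization $\bar\Lambda_i$ of $\Lambda_i$. Run the estimator on $\tau$ of them. With probability at least $0.96$, all of the following hold: $E_i$ has weight at most $100\eps$; $|N-t|\le\eps t$; at least $\tau$ points are observed; and $\dist(\widehat D_t)$ is within $\eps$ of its mean. In that case $\tv(\bar\Lambda_0,D)\le100\eps$ in experiment $0$, and $\tv(\bar\Lambda_1,\widehat D_t)\le101\eps$ in experiment $1$.

With probability at least $0.6$, the output is therefore within $101\eps$ of $\dist(D)$ in experiment $0$. With probability at least $0.6$, it is within $103\eps$ of $\E\dist(\widehat D_t)$ in experiment $1$. The two output laws are $0.05$-close, so these two intervals intersect.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Take $t$ from Lemma~\ref{lem:smooth}. For $y\in\Omega^t$ with empirical distribution $\widehat y$, let
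\[
\varphi(y)=\min\bigl\{1,\ (\dist(\widehat y)/\eps-205)_+\bigr\}.
\]
This function is $1/(\eps t)$-Lipschitz. By the lemma and~\eqref{eq:var}, for every $Q$ we have $|\dist(\widehat Q_t)-\dist(Q)|\le205\eps$ with probability at least $1-\delta$. Hence $\varphi$ is a $411\eps$-rejection rule. Apply case (B) of Proposition~\ref{prop:filter} with $\eta=\eps$. It uses $O(t\log n/\eps^4)$ samples, as claimed.
\end{proof}

\begin{remark}[A logarithmic loss is necessary]
The distance to uniformity can be estimated to any constant accuracy with $O(n/\log n)$ samples~\cite{VV11}, but a $0.01$-faithful improver needs more than $n/10$. To see this, let $D$ be uniform on a random half $S$ of the domain, so that $\dist(D)=1/2$. The replacement distribution of a successful filter must put mass at least $0.49/0.51$ outside $S$. After $n/10$ samples, however, each element lies outside $S$ with conditional probability at most $5/9$.
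\end{remark}

\section{A matching lower bound}

\begin{theorem}\label{thm:lower}
For all sufficiently large $n$ and all integers $1\le q\le n^{1/3}$, there is a property over a domain of size $n$ such that:
\begin{enumerate}[(i)]
\item for every $\eps\in(0,1)$, it has an $\eps$-tester with $O(q/\eps^2)$ samples;
\item every $(0.01,0.09)$-tolerant tester needs $\Omega(q^2\log n)$ samples;
\item every $(0.01,0.04,0.002)$-sampling improver needs $\Omega(q^2\log n)$ samples, preprocessing included, to produce its first output.
\end{enumerate}
\end{theorem}

\paragraph{High-level idea.}
A member of the property encodes $q^2$ codewords of length $\Theta(\log n)$. Most samples reveal one bit of one codeword, but one percent of them are hints that reveal a whole codeword. With the hints, a tester can check consistency as soon as two samples concern the same codeword. Once the hints are deleted, nothing can be checked until a constant fraction of some codeword has been seen.

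\paragraph{The property.}
Let $M=q^2$ and $L=2\lfloor(\log n)/6\rfloor$, so that $M\le2^{2L+4}$. Fix a linear code $\mathcal C\subseteq\{0,1\}^L$ of dimension $L/2$ such that both $\mathcal C$ and its dual have minimum distance greater than $L/10$. A random code works for large $L$, since a Hamming ball of radius $L/10$ has at most $2^{0.47L}$ points.

For each $i\in[M]$, \emph{block $i$} of the domain consists of two \emph{cells}. The data cell contains the points $(i,j,z)$ with $j\in[L]$ and $z\in\{0,1\}$. The hint cell contains the points $(i,c)$ with $c\in\mathcal C$. This uses $M(2L+2^{L/2})\le n$ points, and the unused points form one more cell. The points of block $i$ that are \emph{consistent} with a codeword $c$ are $(i,c)$ and the points $(i,j,c(j))$.

A distribution is in $\cP$ if it gives mass $0.99/M$ to each data cell and $0.01/M$ to each hint cell, and there are $c_1,\dots,c_M\in\mathcal C$ such that its support in each block $i$ is consistent with $c_i$.

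\begin{proof}[Proof of (i)]
Let $\theta=\eps/1000$. The tester first checks that the distribution induced on the $2M+1$ cells is the prescribed one, rather than $\theta$-far from it. This identity test takes $O(\sqrt M/\theta^2)$ samples for error probability $1/10$~\cite{ADK15}. The tester then performs $O(1/\eps)$ rounds of $\mathrm{Poisson}(q)$ samples each. It rejects if some round contains a hint $(i,c)$ and a point of block $i$ inconsistent with $c$. Members of $\cP$ always pass these rounds.

Suppose that $\dist(D)>\eps$, but that the cell masses are $\theta$-close to the prescribed ones. Call a block \emph{typical} if its mass is at most $2/M$ and its hint cell has mass at least $1/(200M)$. The blocks of mass above $2/M$ weigh at most $2\theta$ in total. At most $200M\theta$ blocks have too light a hint cell. So the atypical blocks weigh at most $402\theta$.

Let $v_i$ be the minimum, over $c\in\mathcal C$, of the mass in block $i$ that is inconsistent with $c$. We can turn $D$ into a member of $\cP$ by moving inconsistent mass within its cell, and then moving mass at most $\theta$ between cells. Hence
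\[
\sum_{i\text{ typical}}v_i\ge\eps-403\theta\ge\eps/2 .
\]
In one round, a typical block $i$ receives exactly two samples, a hint followed by a point inconsistent with it, with probability at least
\[
e^{-2q/M}\cdot\frac{q^2}{2}\cdot\frac{1}{200M}\cdot v_i\ \ge\ \frac{v_i}{400e^2}.
\]
These events are independent across blocks, so each round rejects with probability $\Omega(\eps)$. Thus some round rejects with probability at least $9/10$. By Markov's inequality, stopping the rounds after $O(q/\eps)$ samples in total lowers this probability by at most $1/10$.
\end{proof}

\begin{proof}[Proof of (ii) and (iii)]
For $u=(u_1,\dots,u_M)\in(\{0,1\}^L)^M$, let $D_u$ be uniform on the $ML$ points $(i,j,u_i(j))$. If $u\in\mathcal C^M$, then $\dist(D_u)\le0.01$. For any $u$, and any $P\in\cP$ with codewords $c_1,\dots,c_M$,
\begin{equation}\label{eq:hamming}
\tv(D_u,P)\ge\frac1{ML}\sum_{i=1}^M|\{j:u_i(j)\ne c_i(j)\}| .
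\end{equation}
Suppose that at most $\zeta ML$ samples are drawn from $D_u$, where $\zeta>0$ is a small enough absolute constant. Let $\mathcal E$ be the event that every block receives fewer than $L/10$ of them. This event depends only on the sampled positions $(i,j)$, which are independent of $u$. It fails with probability at most $M(10e\zeta)^{L/10}=o(1)$. Since $ML=\Omega(q^2\log n)$, it suffices to show that both tasks are impossible with this many samples.

For (ii), draw $u$ uniformly either from $\mathcal C^M$ or from $(\{0,1\}^L)^M$. In the second case, each $u_i$ is within distance $L/10$ of $\mathcal C$ with probability at most $2^{-0.03L}$. By Markov's inequality and~\eqref{eq:hamming}, we then have $\dist(D_u)>0.09$ with probability $1-o(1)$. By the bound on the dual distance, any set of at most $L/10$ coordinates of a random codeword is uniformly distributed. So the samples have the same law in both cases given $\mathcal E$, and no tester can distinguish them.

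For (iii), draw $u$ uniformly from $\mathcal C^M$. If the improver succeeds, then $\tilde D$ is $0.002$-close to some $P\in\cP$ with $\tv(P,D_u)\le0.042$. By~\eqref{eq:hamming} and the minimum distance of $\mathcal C$, the codewords of $P$ satisfy $c_i=u_i$ for at least $0.58M$ indices $i$. So $\tilde D$ gives mass at least $0.0058-0.002$ to the correct hints $(i,u_i)$, and the first output is a correct hint with probability at least $0.0025$. On the other hand, given samples satisfying $\mathcal E$, each $u_i$ is uniform on an affine space of dimension at least $0.4L$. The first output is therefore a correct hint with probability at most $2^{-0.4L}+o(1)$, a contradiction.
\end{proof}

\end{document}
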